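\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\B{{\mathcal B}}
\def\T{{\mathcal T}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Liv\v{s}ic's theorem for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the periodic Liv\v{s}ic theorem on the Julia set of every rational
map, for H\"older cocycles with values in any Banach algebra, and we find
the optimal H\"older exponent of the solution. No hyperbolicity is assumed.
We also show that bounded periodic data force a bounded cocycle, and that a
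positive proportion of the cycles suffices in the real valued case. The
method applies to endomorphisms of $\PP^k$ and to multimodal interval maps.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $f:X\to X$ be a dynamical system and $A$ a H\"older map from $X$ to a
group $G$. This paper is about the existence of H\"older solutions $\psi$ of
\begin{equation}\label{eq:coh}
\psi(fx)=A(x)\psi(x).
\end{equation}
An obvious necessary condition is that the product of $A$ around each
periodic orbit be trivial. One says that Liv\v{s}ic's theorem holds for $f$
if this condition is also sufficient. When it does, periodic orbits decide
whether two potentials have the same equilibrium states, whether a Central
Limit Theorem degenerates, and whether a group extension is a product.

For transitive uniformly hyperbolic systems and Abelian $G$ the theorem is
due to Liv\v{s}ic~\cite{L}. Parry~\cite{Pa} and Schmidt~\cite{Sc} studied
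non-Abelian cocycles through homoclinic orbits. Kalinin~\cite{K} treated all
matrix cocycles, and showed as well that bounded periodic data imply a
bounded cocycle. Grabarnik \& Guysinsky~\cite{GG} extended Liv\v{s}ic's
theorem to Banach algebras. These proofs rest on uniform shadowing.

Beyond uniform hyperbolicity the conclusions are usually weaker. Katok \&
Mendoza~\cite{KM} obtain a measurable solution with respect to a hyperbolic
measure, as do Backes \& Poletti~\cite{BP} and Zou \& Cao~\cite{ZC} for
matrices. Bruin, Holland \& Nicol~\cite{BHN} and Gou\"ezel~\cite{Go} show
that measurable solutions are H\"older on the pieces of a Markov tower.
Global periodic theorems are known for particular classes, among them
expanding Thurston maps (Li \& Zhang~\cite{LZ}) and maps of
Manneville--Pomeau type (Jenkinson, Zhang \& Zhao~\cite{JZZ}).

A general rational map may have Cremer points, Siegel discs or recurrent
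critical points, and uniform shadowing is not available. For real valued
cocycles, transfer operators can replace it: the work of Denker, Przytycki
\& Urba\'nski~\cite{DPU}, Szostakiewicz, Urba\'nski \& Zdunik~\cite{SUZ} and
Bianchi \& Dinh~\cite{BiD} leads from vanishing variance to a continuous
solution. To our knowledge, the H\"older theorem for general rational maps
has remained open, and so have its matrix versions, even with continuous
solutions.

We prove it for every rational map of degree at least two and every closed
group of invertible elements of a Banach algebra (Theorem~\ref{thm:holo}).
The solution has the same exponent as the cocycle, unless almost all
preimages of some indifferent cycle reach it through critical points. In
that case the exponent drops by an explicit factor, which is optimal
(Theorem~\ref{thm:sharp}). Kalinin's boundedness theorem also holds for every
rational map. So does the positive proportion theorem which Dilsavor \&
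Marshall Reber~\cite{DM} proved for Anosov systems
(Corollary~\ref{cor:prop}). We obtain related results for smooth interval
maps and for endomorphisms of $\PP^k$. When $k\ge2$, we construct the
solution only off the exceptional set of $f$, which is empty for generic $f$.

The proof never closes a general orbit segment. We solve \eqref{eq:coh} near
one repelling cycle and push the solution forward. Two ways of reaching a
point are compared at nearby preimages of the cycle, where the possibly very
long return to the cycle is common to both and cancels. Homoclinic orbits
have been used to study multipliers of rational maps by Eremenko \& van
Strien~\cite{ES} and Ji \& Xie~\cite{JX}, and the forward propagation of a
local solution goes back at least to Zdunik~\cite{Z}.

\section{Cocycles with values in Banach algebras}\label{sec:cocycles}

Let $\B$ be a Banach algebra with unit $1$, and let $G$ be a closed subgroup
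of its group of invertible elements. Throughout, $(X,\rho)$ is a metric
space, $f:X\to X$ is Lipschitz and $0<\alpha\le1$. We write $C^\alpha(U)$
for the Banach algebra of bounded $\alpha$-H\"older maps $U\to\B$. A map
$A:X\to G$ is an \emph{$\alpha$-H\"older cocycle} if
$A^{\pm1}\in C^\alpha(X)$. Put
\[
A_0=1,\qquad A_n(x)=A(f^{n-1}x)\cdots A(fx)A(x).
\]
Real valued functions $\phi$ are included by taking $A=e^\phi$. Their
Birkhoff sums are denoted by $S_n\phi$.

The following limit is the usual holonomy along an inverse branch, cf.
\cite{PW,BHN}.

\begin{lemma}\label{lem:hol}
Let $U\subset X$ be bounded and $o\in U$. Let $h_n:U\to X$ satisfy
$h_0=\id$, $f\circ h_{n+1}=h_n$ and $\Lip h_n\le C\theta^n$ with $\theta<1$.
Put $Q_n=A_n(h_no)$, and assume $\|Q_n\|\,\|Q_n^{-1}\|\le e^{o(n)}$. Then the
maps
\[
H_n(y)=A_n(h_ny)Q_n^{-1}
\]
and their inverses converge in $C^\alpha(U)$, and the limits take values in
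$G$.
\end{lemma}

\begin{proof}
We have $H_{n+1}=H_nE_n$, where
$E_n(y)=Q_nA(h_{n+1}y)A(h_{n+1}o)^{-1}Q_n^{-1}$. The norms of $E_n^{\pm1}-1$
in $C^\alpha(U)$ are at most $e^{o(n)}\theta^{\alpha n}$, which is summable.
Hence both infinite products converge.
\end{proof}

We will sometimes solve \eqref{eq:coh} for an iterate first.

\begin{lemma}\label{lem:iterate}
Suppose that all continuous $f^q$-invariant maps $X\to G$ are constant, and
that $\psi:X\to G$ is continuous with $\psi\circ f^q=A_q\psi$. Then
$A=(\psi\circ f)\,c\,\psi^{-1}$ for some $c\in G$ with $c^q=1$. If $f^nz=z$
and $A_n(z)=1$ for some $z$ and some $n$ coprime to $q$, then $c=1$.
\end{lemma}

\begin{proof}
Since $A(f^qx)A_q(x)=A_q(fx)A(x)$, the map $c=(\psi\circ f)^{-1}A\psi$ is
$f^q$-invariant, hence constant. Therefore
$A_n=(\psi\circ f^n)\,c^n\,\psi^{-1}$ for all $n$, and both claims follow.
\end{proof}

\section{Axiomatic approach for maps with a repelling point}\label{sec:axioms}

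We are given a fixed point $p$ of $f$, an open neighbourhood $U$ of $p$ with
compact closure, and a set $R\subset U$. Our assumptions are:
\begin{enumerate}
\item[(H1)] There is $g:U\to U$ with $f\circ g=\id$, $g(p)=p$ and $\Lip g<1$.
For each $x\in R$ there are $m=m(x)\ge0$ and a Lipschitz map $h$ from a
neighbourhood of $p$ into $X$, with $f^m\circ h=\id$ and $h(p)=x$.
\item[(H2)] For all $n,n'\ge0$ there is a dense set of $x'\in U$ such that
$R$ contains $x'$ and every $x\in U$ with $f^nx=f^{n'}x'$.
\item[(H3)] Every $y\in X$ can be written $y=f^nx$, with $x\in U$, so that
the following holds for some $C,\ell\ge1$. If $x_1$ is near $x$ and $y_2$ is
near $y$, then there is $x_2\in U$ with
\[
f^nx_2=y_2,\qquad \rho(x_1,x_2)\le C\rho(f^nx_1,y_2)^{1/\ell}.
\]
\end{enumerate}

Let $x\in R$. For large $n$, the map $h\circ g^n$ contracts a small compact
ball about $x$ into itself. Its fixed point $z_n=z_n(x)$ satisfies
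\begin{equation}\label{eq:zn}
z_n\to x,\qquad f^{n+m}z_n=z_n,\qquad
A_{n+m}(z_n)=A_n(g^nz_n)A_m(z_n).
\end{equation}
By the \emph{periodic data} of $A$ we mean, in this section, the set of all
these products $A_{n+m}(z_n)$, together with the powers of $A(p)$.

\begin{theorem}\label{thm:main}
Assume (H1)--(H3), and let $A$ be an $\alpha$-H\"older cocycle.
\begin{enumerate}
\item[(a)] If the periodic data all equal $1$, then \eqref{eq:coh} has a
solution $\psi:X\to G$ which is $\alpha/\ell$-H\"older near each $y\in X$,
where $\ell$ is given by (H3).
\item[(b)] If $X$ is compact, and the periodic data and their inverses are
bounded, then $\sup_{n,x}\|A_n(x)^{\pm1}\|<\infty$.
\end{enumerate}
\end{theorem}

Recall that $f$ is \emph{locally eventually onto} if each non-empty open set
is mapped onto $X$ by some iterate.

\begin{corollary}\label{cor:cover}
Let $f$ be a locally eventually onto $C^1$ local diffeomorphism of a closed
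manifold, with a repelling fixed point. If an $\alpha$-H\"older cocycle has
trivial product around every repelling cycle, then \eqref{eq:coh} has an
$\alpha$-H\"older solution.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Use a metric adapted to the fixed point $p$. Let $U$ be a small ball about
$p$, and $R$ the set of all preimages of $p$ in $U$. This set is dense in $U$,
which gives (H2). Condition (H3) holds with $\ell=1$.
\end{proof}

We isolate the extension step, since it is also needed for measurable
solutions.

\begin{lemma}\label{lem:ext}
Let $U$ be an open set satisfying (H3), and let $\Psi:U\to G$ belong to
$C^\alpha(U)$. Suppose that for all $n,n'\ge0$ there is a dense set of
$x'\in U$ such that
\begin{equation}\label{eq:compat}
A_{n'}(x')\Psi(x')=A_n(x)\Psi(x)\quad\text{whenever $x\in U$ and
$f^nx=f^{n'}x'$.}
\end{equation}
Then the formula $\psi(f^nx)=A_n(x)\Psi(x)$, for $x\in U$ and $n\ge0$, defines
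a solution of \eqref{eq:coh} on $X$. It is $\alpha/\ell$-H\"older near each
point.
\end{lemma}

\begin{proof}
Fix $y\in X$ and take $x,n$ as in (H3). Suppose also that $y=f^{n'}x'$ with
$x'\in U$. Choose $x'_j\to x'$ in the dense set. By (H3), applied with
$x_1=x$, there are $x_j\to x$ with $f^nx_j=f^{n'}x'_j$. Equation
\eqref{eq:compat} holds for each pair $(x_j,x'_j)$, and so by continuity for
$(x,x')$. Thus $\psi$ is well defined. Moreover
\[
\psi(fy)=A_{n+1}(x)\Psi(x)=A(y)\psi(y).
\]
Let $y_1,y_2$ be near $y$. Applying (H3) twice gives $x_1,x_2\in U$ with
$f^nx_i=y_i$ and $\rho(x_1,x_2)\le C\rho(y_1,y_2)^{1/\ell}$. The last claim
follows because $A_n\Psi\in C^\alpha(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases $\sup_n\|A(p)^{\pm n}\|<\infty$. By Lemma~\ref{lem:hol}, the
maps $A_n(g^nx)A(p)^{-n}$ and their inverses converge in $C^\alpha(U)$. Call
the first limit $\Psi(x)$.

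(a) Here $A(p)=1$. Letting $n\to\infty$ in \eqref{eq:zn} gives
$\Psi(x)A_m(x)=1$ for $x\in R$. Consequently
\begin{equation}\label{eq:homo}
A_j(x)\Psi(x)=1\qquad\text{for all $x\in R$ and $j\ge m(x)$.}
\end{equation}
Suppose $x,x'\in R$ and $f^nx=f^{n'}x'=y$. For large $j$,
\[
A_j(y)A_n(x)\Psi(x)=1=A_j(y)A_{n'}(x')\Psi(x').
\]
Cancel $A_j(y)$. By (H2) we obtain the hypothesis of Lemma~\ref{lem:ext},
which proves (a).

(b) The maps $A_n(g^n\,\cdot)^{\pm1}$ are bounded on $U$, uniformly in $n$.
Hence \eqref{eq:zn} gives a constant $M$ such that
$\|A_j(x)^{\pm1}\|\le M$ for all $x\in R$ and $j\ge m(x)$. If $x,x'\in R$ and
$f^nx=f^{n'}x'$, then
\[
A_{n'}(x')^{-1}A_n(x)=A_{n'+j}(x')^{-1}A_{n+j}(x)\qquad\text{for all } j.
\]
So this element and its inverse have norm at most $M^2$. By (H2) and the
approximation used in Lemma~\ref{lem:ext}, the same is true when $(x,n)$ is
as in (H3) and $x'$ is any point of $U$ with $f^{n'}x'=f^nx$. Comparing two
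arbitrary pairs with a third one given by (H3), we find
\begin{equation}\label{eq:ratio}
\|A_{n'}(x')^{-1}A_n(x)\|\le M^4\quad\text{whenever $x,x'\in U$ and
$f^nx=f^{n'}x'$.}
\end{equation}
By (H3) and compactness, $X=\bigcup_{n'\le N}f^{n'}(U)$ for some $N$. So for
any $x\in U$ and $n$ we may take $n'\le N$ in \eqref{eq:ratio}. This bounds
$A_n^{\pm1}$ on $U$, uniformly in $n$. Finally, any $y\in X$ equals $f^nx$
for some $x\in U$ and $n$, and $A_j(y)=A_{n+j}(x)A_n(x)^{-1}$.
\end{proof}

\begin{remark}\label{rem:homo}
In (a) the periodic data were used only to obtain $A(p)=1$ and
\eqref{eq:homo}.
\end{remark}

\section{Holomorphic systems}\label{sec:holo}

In this section $f$ is a holomorphic endomorphism of $\PP^k(\mathbb C)$ of
algebraic degree $d\ge2$, and $\rho$ is the Fubini--Study distance. The case
$k=1$ is that of rational maps. Put $D=d^k$. Let $\mu$ be the measure of
maximal entropy and $J$ its support, which is the Julia set if $k=1$. Let
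$\Per_n$ be the set of repelling fixed points of $f^n$ in $J$. The natural
extension $(\hat J,\hat\mu)$ consists of the histories
$\hat x=(x_0,x_1,\dots)$ in $J$, with $fx_{n+1}=x_n$.

We use the following facts; see \cite{BD1,BD2} and \cite[Section 1]{DS}.
\begin{enumerate}
\item[(F1)] The measure $\mu$ is mixing, satisfies $f^*\mu=D\mu$, and vanishes
on proper algebraic subsets. In particular $f^{-1}(J)=J$, and images and
preimages of null sets are null.
\item[(F2)] There is a proper algebraic subset $E=f^{-1}(E)$, the
\emph{exceptional set}, such that $D^{-n}(f^n)^*\delta_y\to\mu$ for every
$y\notin E$. It is empty for generic $f$. If $k=1$, then $E\cap J=\emptyset$.
\item[(F3)] $D^{-n}\sum_{z\in\Per_n}\delta_z\to\mu$.
\item[(F4)] There is $\theta<1$ such that for $\hat\mu$-a.e.\ $\hat x$ there are
$r,C>0$ and holomorphic inverse branches $h_n$ of $f^n$ on the ball
$B(x_0,r)$, with $h_n(x_0)=x_n$ and $\Lip h_n\le C\theta^n$.
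\end{enumerate}
We also need that for every $n$ there are $C,\ell$ with
\begin{equation}\label{eq:loj}
\rho(x,f^{-n}(y))\le C\rho(f^nx,y)^{1/\ell}\qquad\text{for all }x,y\in\PP^k.
\end{equation}
This is the \L ojasiewicz inequality. Indeed, in the chordal metric both
distances are semialgebraic functions of $(x,y)$ with the same zeros, and they
are continuous because $f^n$ is open and finite.

\begin{theorem}\label{thm:holo}
Let $A:J\to G$ be an $\alpha$-H\"older cocycle. The following are equivalent.
\begin{enumerate}
\item[(i)] $A_n(z)=1$ for all $n$ and all $z\in\Per_n\setminus E$.
\item[(ii)] Equation \eqref{eq:coh} holds $\mu$-a.e.\ for some strongly
measurable $\psi:J\to G$.
\item[(iii)] Equation \eqref{eq:coh} has a locally H\"older solution on
$J\setminus E$.
\end{enumerate}
Every solution in (ii) agrees a.e.\ with one as in (iii).

Assume now that $E\cap J=\emptyset$, as is the case for every rational map.
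Then the solution in (iii) is H\"older on $J$. Moreover, for any
$\alpha$-H\"older cocycle,
\[
\sup_n\sup_{z\in\Per_n}\|A_n(z)^{\pm1}\|<\infty
\quad\text{implies}\quad
\sup_n\sup_{x\in J}\|A_n(x)^{\pm1}\|<\infty.
\]
\end{theorem}

\begin{remark}
For a rational map, (i) therefore forces the product of $A$ around each Cremer
cycle to be trivial. Bounded periodic data force the extremal Lyapunov
exponents of $A$ to vanish for every invariant measure on $J$, including
measures on the boundary of a Siegel disc. We do not need to know whether
such measures are limits of repelling cycles.
\end{remark}

\begin{proof}
Let $X=J\setminus E$, so that $f^{-1}(X)=X$. Fix any $\eps\in(0,1)$, and take
the ball $B$ and the families of inverse branches $\T_n$ given by
Proposition~\ref{prop:tree} in the Appendix. By (F2) and \eqref{eq:loj}, every
non-empty open subset of $X$ satisfies (H3), for $f$ and for each of its
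iterates.

\emph{The axioms.} By (F3) there is a repelling periodic point
$p\in B\cap J$. Choose an iterate $F=f^q$ which fixes $p$ and has an inverse
branch $g$ on a small ball $B_0\Subset B$ about $p$, with $g(p)=p$ and
$\Lip g\le1/2$. Put $U=B_0\cap J$. Let $R$ be the set of $x\in U$ such that, for
some $m$, we have $F^mx=p$ and $x$ is not critical for $F^m$. Then (H1) holds
for $F$. The points $z_n(x)$ are fixed by contracting holomorphic inverse
branches, so they are repelling. They lie in $X$.

To check (H2), fix $n,n'$ and a non-empty open set $O\subset U$. Let $Z$ be the
union of the critical values of $F^n$ and $F^{n'}$. The set $F^{n'}(O)$ is open
in $J$, because $F$ is open and $J$ is totally invariant. By (F1) the
relatively open set $F^{n'}(O)\setminus Z$ has positive measure. By
Proposition~\ref{prop:tree}(b) it contains a point $y=h(p)$, with
$h\in\T_{qm}$ for some $m$. Every preimage of $y$ in $U$ under $F^n$ or
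$F^{n'}$ belongs to $R$, and one of its $F^{n'}$-preimages lies in $O$.

\emph{(i) implies (iii).} Theorem~\ref{thm:main}(a), applied to $F$ and $A_q$,
gives a locally H\"older $\psi$ on $X$ with $\psi\circ F=A_q\psi$. Continuous
$F$-invariant maps on $X$ are constant by (F1). By (F3), $\Per_n\cap X$ is
non-empty for all large $n$. So Lemma~\ref{lem:iterate} gives \eqref{eq:coh}.

If $X=J$, then $X$ is compact and $\psi$ is H\"older. In this case
Theorem~\ref{thm:main}(b), applied to $F$ and $A_q$, gives the last assertion
of the theorem. Clearly (iii) implies (ii).

\emph{(ii) implies (iii).} We follow the inverse branch method of \cite{BHN}.
No bunching condition is needed since, as in Butler~\cite{Bu}, a measurable
coboundary has zero Lyapunov exponents.

By Lusin's theorem $\psi$ is continuous on a compact set $K$ with
$\mu(K)>1/2$. Let $\Omega$ be the set of histories such that \eqref{eq:coh}
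holds at every $x_n$, the frequency of visits to $K$ is $\mu(K)$, and both
limits $\lim\frac1n\log\|A_n(x_n)^{\pm1}\|$ exist. By the theorems of Birkhoff
and Kingman, $\hat\mu(\Omega)=1$. On $\Omega$ we have
$A_n(x_n)=\psi(x_0)\psi(x_n)^{-1}$. This and its inverse are bounded along the
visits to $K$, so both limits are zero.

Take branches $h_n$ from Proposition~\ref{prop:tree}(c), and a point
$o\in B\cap J$ with $(h_no)_n\in\Omega$. Lemma~\ref{lem:hol} applies and gives
$H=\lim H_n\in C^\alpha(B\cap J)$. For a.e.\ $y\in B$ we have
$(h_ny)_n\in\Omega$, and so
\[
\psi(y)=A_n(h_ny)\psi(h_ny)=H_n(y)\,\psi(o)\,\psi(h_no)^{-1}\psi(h_ny).
\]
For infinitely many $n$, both $h_no$ and $h_ny$ lie in $K$. Their distance
tends to zero, so $\psi(h_no)^{-1}\psi(h_ny)\to1$ along these $n$. Hence $\psi$
agrees a.e.\ on $B\cap J$ with the H\"older map $\Psi=H\psi(o)$.

Let $N$ be the null set of points where \eqref{eq:coh} fails, together with
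the points of $B\cap J$ where $\psi\ne\Psi$. Its grand orbit is null by (F1).
For $x'\in B\cap J$ outside this grand orbit, both sides of \eqref{eq:compat}
equal $\psi(f^{n'}x')$. Lemma~\ref{lem:ext}, applied to $B\cap J$, now gives a
locally H\"older solution on $X$. It equals $\psi$ off the grand orbit of $N$.
\end{proof}

\section{Refinements and applications}

\subsection{The optimal exponent for rational maps}

Let $k=1$, and let $O\subset J$ be an indifferent cycle. If $f^nx\in O$, let
$\nu(x)$ be the local degree of $f^n$ at $x$. This does not depend on $n$,
because $O$ contains no critical point. The function $\nu$ is bounded, since
the orbit of $x$ meets each critical point at most once. As the backward orbit
of $O$ is infinite, we may define
\[
\kappa(O)=\text{the least value which $\nu$ takes infinitely often.}
\]
Let $\kappa(f)$ be the maximum of $\kappa(O)$ over the finitely many
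indifferent cycles in $J$. If there are none, put $\kappa(f)=1$.

\begin{theorem}\label{thm:sharp}
Let $f$ be a rational map of degree at least two, and $0<\alpha\le1$. If
$A:J\to G$ is $\alpha$-H\"older, then every continuous solution of
\eqref{eq:coh} is $\alpha/\kappa(f)$-H\"older. For every $f$ and $\alpha$ this
exponent is best possible, already for real valued cocycles.
\end{theorem}

\begin{remark}
We have $\kappa(f)=1$ unless a critical orbit lands on an indifferent cycle.
So there is no loss for quadratic polynomials. On the other hand,
$f(z)=z(1-z)^m$ has $\kappa(f)\ge m$, as one sees from the fixed point $0$.
\end{remark}

\begin{proof}
Let $\psi$ be a continuous solution. Let $\Delta$ be the set of points of $J$
near which $\psi$ is not $\alpha$-H\"older. We make three observations.

First, $\Delta$ contains no repelling periodic point $z$. Indeed, let $g$ be
the contracting inverse branch of $f^q$ fixing $z$. Then $A_q(z)=1$ and
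$\psi(y)=\lim A_{qn}(g^ny)\psi(z)$, so Lemma~\ref{lem:hol} applies.

Second, if $\psi$ is $\beta$-H\"older near $fx$, with $\beta\le\alpha$, then it
is so near $x$, because $\psi=A^{-1}(\psi\circ f)$. In particular
$f(\Delta)\subset\Delta$.

Third, suppose $x\in J\setminus\Delta$ and $f^n$ has local degree $\nu$ at $x$.
In suitable coordinates $f^n$ is $z\mapsto z^\nu$, so the identity
$\psi\circ f^n=A_n\psi$ shows that $\psi$ is $\alpha/\nu$-H\"older near $f^nx$.

Some iterate $f^N$ maps the non-empty relatively open set $J\setminus\Delta$
onto $J$. Hence $\Delta$ consists of critical values of $f^N$, and is finite.
Each point of $\Delta$ therefore lands on a cycle $O\subset\Delta$, which must
be indifferent. Choose $x\notin\Delta$ in the backward orbit of $O$ with
$\nu(x)=\kappa(O)$. Then $\psi$ is $\alpha/\kappa(O)$-H\"older near $O$, and
hence near each preimage of $O$. The first claim follows by compactness.

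We turn to optimality. Continuous real solutions are unique up to a constant.
So it is enough to find $u:J\to\R$ which is $\beta$-H\"older for
$\beta=\alpha/\kappa(f)$ and for no larger exponent, such that
$\phi=u\circ f-u$ is $\alpha$-H\"older. If $\kappa(f)=1$, take
$u=\rho(\cdot,y)^\alpha$ with $y\in J$, and recall that $J$ is perfect.

Otherwise let $\kappa(O)=\kappa(f)\ge2$. The set $\Sigma$ of points in the
backward orbit of $O$ with $\nu<\kappa(O)$ is finite and forward invariant, and
it contains $O$. Fix $y\in O$ and a local coordinate $\zeta$ vanishing at $y$.
For $x\in\Sigma$, let $n(x)\ge0$ be the least $n$ with $f^nx=y$. Define
\[
u=|\zeta\circ f^{n(x)}|^\beta\qquad\text{near each }x\in\Sigma,
\]
and extend $u$ so that it is smooth off $\Sigma$. There are three kinds of
point to check.
\begin{itemize}
\item Near $x\in\Sigma\setminus\{y\}$ we have $\phi=0$, since $n(fx)=n(x)-1$.
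\item Near $y$ the return map is $\zeta\mapsto\zeta w(\zeta)$ with $|w(0)|=1$.
So $\phi=|\zeta|^\beta(|w(\zeta)|^\beta-1)$, which is Lipschitz.
\item Near $x\in f^{-1}(\Sigma)\setminus\Sigma$ the function $u\circ f$ is a
smooth multiple of $|z-x|^{\beta\nu(x)}$, in a local coordinate $z$. Here
$\beta\nu(x)\ge\alpha$.
\end{itemize}
Elsewhere $\phi$ is smooth. So $\phi$ is $\alpha$-H\"older, whereas $u|J$ has no
exponent larger than $\beta$ at $y$.
\end{proof}

\subsection{Multimodal interval maps}

No condition on the growth of derivatives along critical orbits is needed on
the interval either.

\begin{theorem}\label{thm:interval}
Let $f:I\to I$ be a locally eventually onto $C^\infty$ map of a compact
interval, with non-flat critical points. Let $A:I\to G$ be a H\"older cocycle.
If $A_n(z)=1$ whenever $z$ is a repelling fixed point of $f^n$, then
\eqref{eq:coh} has a H\"older solution on $I$. If these products and their
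inverses are merely bounded, then $\sup_{n,x}\|A_n(x)^{\pm1}\|<\infty$.
\end{theorem}

\begin{proof}
By Martens, de Melo \& van Strien~\cite{MMS} there is $n_0$ such that all
cycles of period greater than $n_0$ are repelling. Since $f$ is locally
eventually onto, the points of period at most $n_0$ form a closed nowhere dense
set. For the same reason, any interval in the complement of this set contains a
fixed point of $f^n$ for all large $n$, and such a point is repelling.

We may thus choose a repelling periodic point $p$ whose cycle avoids the
forward orbits of the critical points and of $\partial I$. Let $F=f^q$ fix $p$.
Let $U$ be a small open interval about $p$, and $R$ the set of all
$F$-preimages of $p$ in $U$. Then (H1) holds. So does (H2), because $R$ is
dense in $U$.

To check (H3), choose $N$ with $F^N(U)=I$. By non-flatness there are $c,\ell$
such that $|F^Na-F^Nb|\ge c|a-b|^\ell$ whenever $F^N$ is monotone on $[a,b]$. If
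$y$ is interior to $I$, choose $x\in U$ at which $F^N-y$ changes sign. Then
$F^N$ is monotone near $x$, and (H3) follows. If $y\in\partial I$, take any
$x\in U$ with $F^Nx=y$. Each small one-sided neighbourhood of $x$ is mapped
monotonically onto a neighbourhood of $y$ in $I$, and we choose $x_2$ on the
same side of $x$ as $x_1$.

Now apply Theorem~\ref{thm:main} to $F$ and $A_q$, and then
Lemma~\ref{lem:iterate}.
\end{proof}

\section{Liv\v{s}ic theorems with partial periodic data}

We return to an arbitrary endomorphism of $\PP^k$, with the notation of
Section~\ref{sec:holo}. By (F3), $\#\Per_n\sim D^n$.

\begin{theorem}\label{thm:prop}
Let $\phi:J\to\R$ be H\"older. Then either $\phi=c+u\circ f-u$ on
$J\setminus E$, with $c$ constant and $u$ locally H\"older, or for every $L>0$
\[
\lim_{n\to\infty}\ \sup_{t\in\R}\
D^{-n}\,\#\{z\in\Per_n:\ |S_n\phi(z)-t|\le L\}=0.
\]
\end{theorem}

\begin{corollary}\label{cor:prop}
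Let $f$ be a rational map of degree $d\ge2$, and let $\phi:J\to\R$ be
$\alpha$-H\"older. If
\[
\limsup_{n\to\infty}d^{-n}\,\#\{z\in\Per_n:\ S_n\phi(z)=0\}>0,
\]
then $\phi=u\circ f-u$ for an $\alpha/\kappa(f)$-H\"older function $u$ on $J$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:prop}]
The first alternative of Theorem~\ref{thm:prop} must hold. One cycle with zero
sum gives $c=0$. Now apply Theorem~\ref{thm:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
Assume that the first alternative fails. Let $t_n$ be any real numbers, and put
$Z_n=\{z\in\Per_n:|S_n\phi(z)-t_n|\le L\}$. Pass to a subsequence along which
$D^{-n}\#Z_n\to\eta$. We must show that $\eta=0$.

The sets $Z_n$ are $f$-invariant. So any limit of
$D^{-n}\sum_{z\in Z_n}\delta_z$ is invariant, and it is dominated by $\mu$ by
(F3). By ergodicity,
\begin{equation}\label{eq:eta}
D^{-n}\sum_{z\in Z_n}\delta_z\to\eta\mu .
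\end{equation}
Fix $\eps\in(0,1)$ and an integer $K\ge2$. We will prove that
$\eta\le1/K+\eps$.

\emph{Branches with separated sums.} Take $B$, $\T_n$, $p$, $F=f^q$, $g$, $B_0$
and $R$ as in the proof of Theorem~\ref{thm:holo}, for this $\eps$. Subtracting
a constant from $\phi$ and adjusting $t_n$, we may assume $S_q\phi(p)=0$. By
Lemma~\ref{lem:hol}, $S_{qn}\phi\circ g^n$ converges uniformly on $B_0\cap J$ to
a continuous function $v$.

If $S_{qm(x)}\phi(x)+v(x)=0$ for all $x\in R$, then Remark~\ref{rem:homo} and
Lemma~\ref{lem:iterate} give the first alternative. So there is $x\in R$ for
which this number $\delta$ is non-zero. Changing signs, we may assume
$\delta>0$. Put $m=m(x)$, and let $h_0$ be the local inverse of $F^m$ sending
$p$ to $x$.

Choose a small closed ball $V\subset B_0$ about $p$ such that
$\mu(\partial V)=0$, $h_0(V)\subset B_0$, and
$(S_{qm}\phi+v)\circ h_0>\delta/2$ on $V\cap J$. For large $N$ the map
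$a=g^N\circ h_0$ is an inverse branch of $f^r$, where $r=q(N+m)$, and it
satisfies
\[
a(V)\subset V,\qquad \Lip a\le1/2,\qquad
S_r\phi\circ a>\delta/4\ \text{ on }V\cap J.
\]
Consider the branches $g^i\circ a^j$ and their sums
$\sigma_{i,j}=S_{qi+rj}\phi\circ g^i\circ a^j$. Since $g$ and $a$ are
contractions, and the sums along $g$ are bounded, there is $C_0$ independent of
$i,j$ such that on $V\cap J$
\[
j\delta/4-C_0\le\sigma_{i,j}\le C_0(j+1),\qquad
|\sigma_{i,j}-\sigma_{i,j}(p)|\le C_0.
\]
By Proposition~\ref{prop:tree}(a), after enlarging $C_0$, we also have
\[
|S_n\phi\circ h-S_n\phi(hp)|\le C_0\quad\text{on $V\cap J$, for all $n$ and all
$h\in\T_n$.}
\]

Take a rapidly increasing sequence $j_1<\dots<j_K$, and put $s=rj_K$ and
$i_l=(s-rj_l)/q$. Then $b_l=g^{i_l}\circ a^{j_l}$, for $1\le l\le K$, are inverse
branches of the same iterate $f^s$. We can arrange that the numbers
$\sigma_l=S_s\phi(b_lp)$ differ pairwise by more than $2L+4C_0$. In particular
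the branches are distinct, so their images $b_l(V)\subset V$ are disjoint. By
(F1), their union $W$ satisfies
\[
\mu(W)=KD^{-s}\mu(V),\qquad\mu(\partial W)=0.
\]

\emph{Counting cycles.} Let $\mathcal H_n$ be the set of $h\in\T_{n-s}$ with
$h(V)\subset V$. By Proposition~\ref{prop:tree}(a) and (b),
\[
\#\mathcal H_n\ge(1-\eps-o(1))\,\mu(V)D^{n-s}.
\]
For large $n$ and $h\in\mathcal H_n$, the map $b_l\circ h$ is a contraction of
$V$ which preserves $V\cap J$. Its fixed point $z_{l,h}$ lies in
$\Per_n\cap b_l(V)$. These points are distinct. Indeed $z=z_{l,h}$ determines
$l$, and the value $h(z)=f^sz$ determines $h$. Furthermore
\[
|S_n\phi(z_{l,h})-\sigma_l-S_{n-s}\phi(hp)|\le2C_0.
\]
So for each $h$, at most one of the $K$ points $z_{l,h}$ belongs to $Z_n$. With
(F3) this gives
\[
\#(Z_n\cap W)\le\#(\Per_n\cap W)-(K-1)\#\mathcal H_n
\le(1+K\eps+o(1))\,\mu(V)D^{n-s}.
\]
By \eqref{eq:eta}, the left hand side equals $(\eta K+o(1))\mu(V)D^{n-s}$. As
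$\mu(V)>0$, we obtain $\eta\le1/K+\eps$. Since $K$ and $\eps$ were arbitrary,
$\eta=0$.
\end{proof}

\section{Appendix}

The next proposition repackages the inverse branches of Briend \&
Duval~\cite{BD1}. We keep the notation of Section~\ref{sec:holo}. Note that two
holomorphic inverse branches of $f^n$ on a ball either coincide or have
disjoint images.

\begin{proposition}\label{prop:tree}
Let $0<\eps<1$. There are a ball $B$ centred in $J$, with
$\overline B\cap E=\emptyset$, and families $\T_n$ of holomorphic inverse
branches of $f^n$ on $B$, with the following properties.
\begin{enumerate}
\item[(a)] If $h\in\T_{n+1}$ then $f\circ h\in\T_n$. There is $C$ such that
$\Lip h\le C\theta^n$ for all $n$ and all $h\in\T_n$.
\item[(b)] There is $\tau\ge1-\eps$ such that
$D^{-n}\sum_{h\in\T_n}\delta_{h(y)}\to\tau\mu$ for every $y\in B$.
\item[(c)] If $\hat\mu(\Omega)=1$, there are $h_n\in\T_n$ with
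$f\circ h_{n+1}=h_n$ such that $(h_ny)_n\in\Omega$ for $\mu$-a.e.\ $y\in B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $f^*\mu=D\mu$, we have $\hat\mu=\int\hat\mu_y\,d\mu(y)$. Here $\hat\mu_y$
is the law of the history of $y$ obtained by choosing successive preimages
uniformly, with multiplicity. Pick $x_0\in J\setminus E$ such that (F4) holds for
$\hat\mu_{x_0}$-a.e.\ history.

Let $B=B(x_0,r)$. Let $\T_n$ be the set of inverse branches $h$ of $f^n$ on $B$
such that $\Lip(f^{n-j}\circ h)\le C\theta^j$ for $0\le j\le n$. Then (a) holds.
Let $Y$ be the set of sequences $h_n\in\T_n$ with $f\circ h_{n+1}=h_n$. We
identify $Y$ with a closed set of histories of $x_0$. If $r$ is small and $C$ is
large, then $\overline B\cap E=\emptyset$ and $\tau:=\hat\mu_{x_0}(Y)\ge1-\eps$.
The numbers $\tau_n=D^{-n}\#\T_n$ decrease to $\tau$.

For $N\le n$ and $y\in B$,
\[
D^{-n}\sum_{h\in\T_n}\delta_{h(y)}\le
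D^{-n}\sum_{h\in\T_N}(f^{n-N})^*\delta_{h(y)}.
\]
The points $h(y)$ lie outside $E$. So by (F2) the right hand side tends to
$\tau_N\mu$ as $n\to\infty$. Hence every limit of the left hand side is at most
$\tau\mu$. Such a limit has mass $\tau$, and (b) follows.

For $y\in B\cap J$, consider the map $(h_n)\mapsto(h_ny)$ on $Y$. Distinct
elements of $\T_n$ give distinct preimages of $y$, each of weight $D^{-n}$. So
this map carries $\hat\mu_{x_0}|Y$ to a restriction of $\hat\mu_y$. Therefore
$(h_ny)_n\in\Omega$ for $\mu\times\hat\mu_{x_0}$-a.e.\ pair in $B\times Y$, and
(c) follows from Fubini's theorem.
\end{proof}

\end{document}
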